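\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{On viscous non-resistive magnetohydrodynamics in a bounded convex domain with small data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional incompressible MHD equations with viscosity and without resistivity, in a bounded domain with no-slip walls. We prove that a nonzero constant magnetic field is nonlinearly stable in a class of domains which contains every smooth convex domain of positive curvature. For these domains this answers a question of Tan and Wang, who treated a flat layer. The new difficulty is that the field is necessarily tangent to the wall somewhere. Small, smooth, compatible perturbations produce global smooth solutions, which converge at a high algebraic rate to a magnetostatic equilibrium. The limit is in general not constant; it is the unique minimizer of the magnetic energy among the rearrangements of the initial field. We also show that the same statement is false in a spherical shell.
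\end{abstract}

\noindent{\em Mathematics Subject Classification\/}: 35Q35, 76W05, 35B40, 76E25

\noindent{\em Keywords\/}: non-resistive MHD, bounded domain, global solutions, magnetic relaxation, orthogonal polynomials

\section{Introduction}

This paper concerns a viscous, incompressible, perfectly conducting fluid which fills a bounded container $\Omega\subset\R^3$ and is threaded by a nearly uniform magnetic field. The velocity $u$, the magnetic field $B$, and the total pressure $P$ satisfy
\begin{equation}\label{mhd}
\begin{split}
u_t+u\cdot\na u-\nu\Delta u+\na P&=B\cdot\na B,\\
B_t+u\cdot\na B&=B\cdot\na u,\\
\dv u=\dv B&=0
\end{split}
\end{equation}
in $\Omega\times(0,\infty)$, where $\nu>0$, together with
\begin{equation}\label{bc}
u|_{\p\Omega}=0,\qquad (u,B)|_{t=0}=(u_0,B_0).
\end{equation}
The equation for $B$ has no diffusion and needs no boundary condition. Every constant field is a steady state. A nonzero one becomes $e_3=(0,0,1)$ after a rotation and a rescaling that changes only $\nu$, and we write
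\[
b\coloneqq B-e_3 .
\]
Tan and Wang \cite{TW} proved that $e_3$ is stable in the layer $\R^2\times(0,1)$, under perturbations which keep the ends of the field lines in place. In \cite[Section~2]{TW} they name the case of a curved boundary, such as that of a smooth bounded domain, as the final goal of this theory. We solve this problem for domains of the form
\begin{equation}\label{domain}
\Omega=\bigl\{x=(x',x_3)\colon x'\in\omega,\ (x_3-g(x'))^2<h(x')\bigr\}.
\end{equation}
Here $\omega\subset\R^2$ is a smooth, bounded, simply connected domain, $g,h\in C^\infty(\overline\omega)$, $h>0$ in $\omega$, and $h=0$, $\na h\ne0$ on $\p\omega$.

Every bounded convex domain with smooth boundary of positive Gauss curvature has this form, whichever direction is called vertical. Indeed, let $\omega$ be its shadow, and let $g(x')$ and $h(x')^{1/2}$ be the height of the midpoint and the half-length of the vertical chord over $x'$. These functions are smooth in $\omega$ by the implicit function theorem. At a point where $e_3$ is tangent to $\p\Omega$, a defining function of $\Omega$ vanishes to exactly second order in $x_3$. By the Malgrange preparation theorem, it is locally a nonvanishing multiple of a monic quadratic polynomial in $x_3$ whose coefficients are smooth in $x'$. This gives the required behavior of $g$ and $h$ at $\p\omega$.

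Smooth divergence-free data determine formally all the derivatives $u^{(j)}=\p_t^ju(0)$, $j\ge0$, once the pressure is eliminated by the Leray projector. We call the data \emph{compatible} if every $u^{(j)}$ vanishes on $\p\Omega$. This is necessary for the solution to be smooth up to $t=0$. Our main result reads as follows.

\begin{thm}[Global existence and relaxation]\label{T1}
Let $\Omega$ be given by \eqref{domain}, and let $m\ge10$ be an integer. There exist $\varepsilon_0,C>0$, depending only on $\Omega$, $\nu$, and $m$, with the following property. If $u_0,B_0\in C^\infty(\overline\Omega)$ are divergence-free and compatible, and
\begin{equation}\label{small}
\varepsilon\coloneqq\|u_0\|_{C^{2m}}+\|B_0-e_3\|_{C^{2m}}\le\varepsilon_0,
\end{equation}
then \eqref{mhd}--\eqref{bc} has a unique solution $u,B\in C^\infty(\overline\Omega\times[0,\infty))$, and $\|B(t)-e_3\|_{C^{m-3}}\le C\varepsilon$ for all $t\geq0$. Moreover, there is $B_\infty\in C^{m-3}(\overline\Omega)$ with
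\begin{equation}\label{mhs}
B_\infty\cdot\na B_\infty=\na P_\infty,\qquad\dv B_\infty=0,
\end{equation}
such that, for $0\le k\le m-5$ and $t\ge0$,
\begin{equation}\label{decay}
(1+t)\|u(t)\|_{C^{k+1}}+\|B(t)-B_\infty\|_{C^k}\le C\varepsilon(1+t)^{-(m-4-k)} .
\end{equation}
\end{thm}

Nothing is assumed about the field lines of $B_0$. The magnetic flux through the wall and the map between the two ends of the field lines are conserved, so in general $B_\infty\ne e_3$.

The first difficulty is therefore that the final state is not known in advance. The physical energy tends to an unknown limit and gives no rate of decay. We deal with this by the idea which Kukavica and O\.za\'nski \cite{KO} used for an elastic body immersed in a viscous fluid, whose final position is also unknown. They leave out the lowest order energy and work with modified energies, going back to \cite{IKLT}, for derivatives which annihilate every possible final state. The undifferentiated velocity then drops out of the dissipation, and they recover it from the no-slip walls by integrating in the vertical direction. The final state is identified only at the end, from conservation laws.

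In our problem the final states form an infinite-dimensional family, and the derivative which annihilates all of them is $\p_t$. The corresponding dissipation is
\begin{equation}\label{defD}
D\coloneqq\|\na u_t\|_{L^2}^2+\|B\cdot\na u\|_{L^2}^2 ,
\end{equation}
and we recover $u$ from the wall by a Hardy inequality along the field lines. Since $D$ does not control $\na u$, it yields decay only in combination with a bound on high derivatives, as in the two-tier method of \cite{GT,TW}.

The second difficulty is to obtain such a bound. In a layer, horizontal derivatives preserve the boundary condition and commute with $\p_3$, and the vertical derivatives are found from the equations because $e_3$ is transversal to the wall. In a bounded domain, tangential vector fields do not in general commute with $\p_3$, and transversality always fails somewhere. We replace tangential derivatives by two operators of second order. In the unit ball they are
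\begin{equation}\label{defLN}
L\coloneqq-\Delta+(S+1)(S+2),\qquad N\coloneqq-\Delta+S(S+1),\qquad\text{where } S\coloneqq y\cdot\na .
\end{equation}
The operator $L$ is symmetric without any boundary condition, $N$ preserves both incompressibility and the no-slip condition, and $\na N=L\na$. Thus $N^ku$ is an admissible test function, and it measures $\na u$ and $b$ in the norms generated by $L$. The Hardy inequality shows that $D$ controls $\na u$ with the loss of exactly one derivative in this scale, which is just enough to close the estimates.

To describe the limit, we call $B'$ a \emph{rearrangement} of $B$ if $B'\circ\eta=B\cdot\na\eta$ for a volume-preserving bi-Lipschitz homeomorphism $\eta$ of $\overline\Omega$ which is the identity on $\p\Omega$. Such a field $B'$ may have tangential discontinuities.

\begin{thm}\label{T2}
If $\varepsilon_0$ is sufficiently small, then $B_\infty$ is the unique minimizer of $\int_\Omega|B|^2$ among the rearrangements of $B_0$. In particular, $B_\infty=e_3$ if and only if $B_0$ is a rearrangement of $e_3$. Moreover, every smooth divergence-free field $B_*$ which is sufficiently close to $e_3$ in $C^{2m+3}$ has a rearrangement $B_0$ which, with a suitable $u_0$, satisfies the assumptions of Theorem~\ref{T1}.
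\end{thm}

The last assertion shows that compatibility does not restrict the topology of the field. Some assumption on the shape of the container, on the other hand, is necessary.

\begin{prop}\label{P3}
For every $m\geq10$, the statement of Theorem~\ref{T1} is false for $\Omega=\{1<|x|<2\}$.
\end{prop}

What we disprove in the shell is smooth relaxation. We do not decide whether small solutions are global there, or in other domains outside the class \eqref{domain}.

Global existence for \eqref{mhd} near a constant field was proved in $\R^2$ in \cite{LXZ,RWXZ} and in $\R^3$ in \cite{XZ,AZ,DZ}. On the torus it is known under symmetry or Diophantine assumptions \cite{PZZ,CZZ}. The results with no-slip walls include a strip parallel to the field \cite{RXZ} and layers transversal to it \cite{TW,W}. To our knowledge, no such nonlinear result was available in a bounded domain of $\R^3$. For the construction of equilibria by relaxation we refer to Moffatt \cite{M}, and to \cite{BFV,CL,EP} for recent positive and negative results. The related question of Parker, whether small perturbations lead to current sheets, is reviewed in \cite{PH}. Equilibria near a constant field in a periodic layer were constructed by a Nash--Moser iteration in \cite{BW}. The operators \eqref{defLN} and the lifting to a sphere used below come from the theory of orthogonal polynomials in the ball \cite{DX,X}. Invariant spaces of polynomial vector fields are also a classical tool for inertial waves in a rotating ellipsoid \cite{BR,CV}, which suggested their use here.

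Section~\ref{S2} introduces the norms generated by $L$, transfers the equations to the ball, and gives the Hardy inequality and a local existence lemma. Section~\ref{S3} contains the proof of Theorem~\ref{T1}, followed by those of Theorem~\ref{T2} (Section~\ref{S34}) and Proposition~\ref{P3} (Section~\ref{S35}).

\section{Preliminary results}\label{S2}

The positive constants $C$ and $c$, and those implicit in $\lec$ and $\sim$, may depend on $\Omega$, $\nu$, $m$, and the orders of the norms involved. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2$, over $\Omega$ or over the unit ball $\BB$. The usual Sobolev norms are always written as $\|\cdot\|_{H^k}$. Scalar operators act on vectors componentwise, repeated indices are summed, and $(w\otimes w'):\na\psi=w\cdot(w'\cdot\na\psi)$.

\subsection{A scale of norms on the ball}\label{S21}

Let $\rho\coloneqq1-|y|^2$ and $A\coloneqq I-y\otimes y$, so that $Ay=\rho y$ and $\rho I\le A\le I$ in $\BB$. The operators \eqref{defLN} can be written as
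\begin{equation}\label{divform}
Lf=2f-\dv(A\na f),\qquad Nf=-\rho\dv(\rho^{-1}A\na f).
\end{equation}
Set $L'\coloneqq-\Delta+(S+2)(S+3)$. From $\p_jS=(S+1)\p_j$, $S(\rho f)=\rho(S+2)f-2f$, and $\Delta(\rho f)=\rho\Delta f-4Sf-6f$ we obtain
\begin{equation}\label{inter}
\p_jN=L\p_j,\qquad\p_jL=L'\p_j,\qquad N(\rho f)=\rho L'f,\qquad L-N=2S+2 .
\end{equation}
Hence $L$ preserves divergence-free fields, and $N$ preserves the space
\[
\cV\coloneqq\{\psi\in C^\infty(\overline\BB;\R^3)\colon\dv\psi=0,\ \psi|_{\p\BB}=0\}.
\]

Since $Ay=0$ on $\p\BB$, the operator $L$ is symmetric on all of $C^\infty(\overline\BB)$. Let $\cP_n$ be the space of polynomials of degree at most $n$, and $\cH_n$ the orthogonal complement of $\cP_{n-1}$ in $\cP_n$. As $L-(n+1)(n+2)$ maps $\cP_n$ into $\cP_{n-1}$, symmetry shows that it vanishes on $\cH_n$. We define
\[
\|f\|_r\coloneqq\|L^{r/2}f\|\quad(r\in\R),\qquad[f]_k^2\coloneqq\sum_{2j\le k}\|\p_t^jf\|_{k-2j}^2\quad(k=0,1,2,\dots).
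\]

These are ordinary Sobolev norms on a sphere. Regard $f(y)$ as a function on $\Sp^4=\{(y,z)\in\R^3\times\R^2\colon|y|^2+|z|^2=1\}$. Then $\int_{\Sp^4}f=2\pi\int_\BB f$ and $Lf=(2-\Delta_{\Sp^4})f$, so $\|f\|_r\sim\|f\|_{H^r(\Sp^4)}$. Consequently, for $\chi\in C^\infty(\overline\BB)$, $r\in\R$, and integers $k\ge0$,
\begin{equation}\label{calc}
\|\chi f\|_r\lec_\chi\|f\|_r,\qquad\|L^k(\chi f)-\chi L^kf\|_r\lec_\chi\|f\|_{r+2k-1},\qquad\|f\|_{L^\infty}\lec\|f\|_3 ,
\end{equation}
and $\|f\|_k\lec\|f\|_{H^k(\BB)}$. The operator $Y_j\coloneqq\rho\p_j$ has order one in this scale, since it is induced by the vector field $|z|^2\p_{y_j}-y_j\,z\cdot\na_z$, which is tangent to $\Sp^4$.

Let $\p^i$ denote a composition of time derivatives and smooth differential operators on $\Sp^4$ of total weight at most $i$, where $\p_t$ counts twice. By the Sobolev embedding,
\begin{equation}\label{prod}
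\|\p^if\,\p^jf'\|_{L^2(\Sp^4)}\lec[f]_{i+3}[f']_j ,
\end{equation}
and the right-hand side may be replaced by $\|f\|_{i+3}\|f'\|_j$ if no time derivative occurs. We always apply \eqref{prod} with $i\le j$, so that $i\le m$ whenever $i+j\le2m+1$. It implies in particular that $[ff']_k\lec[f]_k[f']_k$ for $k\ge5$.

\begin{lem}\label{L4}
Let $f,\psi\in C^\infty(\overline\BB)$, with $\psi=0$ on $\p\BB$. Then
\begin{align}
\|\na\psi\|_{-1}&\le\|\rho^{-1/2}\psi\|,\label{La}\\
\|\psi\|_r&\lec\|\na\psi\|_{r-1},\qquad r\in\R,\label{Lb}\\
\|\psi/\rho\|_r&\lec\|\na\psi\|_r,\qquad r\ge0,\label{Lc}\\
\|f\|_{C^k(\overline\BB)}&\lec\|f\|_{2k+3},\qquad k=0,1,2,\dots\label{Ld}
\end{align}
\end{lem}

\begin{proof}
By density we may assume that $f$ and $\psi/\rho$ are polynomials. By \eqref{divform} and \eqref{inter}, $N$ is symmetric on $\rho\cP_{n-2}$ with respect to the weight $\rho^{-1}$, and $N-n(n+1)$ maps this space into $\rho\cP_{n-3}$. Therefore $\psi=\sum_{n\ge2}\psi_n$, where $\psi_n\in\rho\cP_{n-2}$ is orthogonal to $\rho\cP_{n-3}$ with this weight, and $N\psi_n=n(n+1)\psi_n$. By \eqref{inter}, $L\na\psi_n=n(n+1)\na\psi_n$, so that
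\[
\|\na\psi\|_r^2=\sum_n(n(n+1))^r\|\na\psi_n\|^2 .
\]
Now \eqref{La} follows from
\[
\|\na\psi_n\|^2\le\int_\BB\rho^{-1}A\na\psi_n\cdot\na\psi_n=n(n+1)\|\rho^{-1/2}\psi_n\|^2 .
\]
Next, $\psi_n$ is orthogonal to $\cP_{n-3}$ in the unweighted $L^2$, and thus it belongs to $\cH_{n-2}\oplus\cH_{n-1}\oplus\cH_n$. Hence $n^2\|\psi_n\|^2\lec(L\psi_n,\psi_n)\lec\|\na\psi_n\|^2$ and $\|\psi\|_r^2\lec\sum_nn^{2r}\|\psi_n\|^2$, which gives \eqref{Lb}.

For $r=0$, \eqref{Lc} is the classical Hardy inequality. If $r>0$ and $p_j\in\cP_{2^{j+1}}$, then Young's inequality for sequences gives
\begin{equation}\label{dyadic}
\Bigl\|\sum_jp_j\Bigr\|_r^2\lec\sum_j4^{jr}\|p_j\|^2 .
\end{equation}
We obtain \eqref{Lc} by taking $p_j=\rho^{-1}\sum_{2^j\le n<2^{j+1}}\psi_n$ and applying the case $r=0$ to each $p_j$.

Finally, let $L_0\coloneqq L-2$. Integration by parts yields
\[
(L_0f,Sf)=\|Sf\|^2-\frac12(L_0f,f)+\frac12\int_{\p\BB}A\na f\cdot\na f .
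\]
Thus $\|\na f\|^2=(L_0f,f)+\|Sf\|^2\lec\|Lf\|^2$. Applying this to the dyadic blocks of $f$ and using \eqref{dyadic}, we get $\|\na f\|_r\lec\|f\|_{r+2}$ for $r\ge0$. Together with \eqref{calc}, this proves \eqref{Ld}.
\end{proof}

\subsection{Transfer to the ball}\label{S22}

Let $\varphi$ be an orientation-preserving diffeomorphism of the closed unit disk onto $\overline\omega$. The function $\sigma(y')\coloneqq\bigl(h(\varphi(y'))/(1-|y'|^2)\bigr)^{1/2}$ is smooth and positive on the closed disk, and
\[
\Phi(y)\coloneqq\bigl(\varphi(y'),\ g(\varphi(y'))+\sigma(y')y_3\bigr)
\]
is a diffeomorphism of $\overline\BB$ onto $\overline\Omega$ which maps vertical chords to vertical chords. Its Jacobian $J$ depends only on $y'$. For a vector field $w$ in $\Omega$ let $w^\sharp\coloneqq J(\na\Phi)^{-1}w\circ\Phi$, and set
\[
v\coloneqq u^\sharp,\qquad\beta\coloneqq b^\sharp,\qquad G\coloneqq J^{-1}(\na\Phi)^T\na\Phi,\qquad M\coloneqq J^{-1}G,\qquad\kappa\coloneqq\sigma^{-1}.
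\]
The map $w\mapsto w^\sharp$ preserves the divergence-free condition. Moreover $(w,z)=(Gw^\sharp,z^\sharp)$ and
\[
(w\cdot\na z-z\cdot\na w)^\sharp=w^\sharp\cdot\na(z^\sharp/J)-z^\sharp\cdot\na(w^\sharp/J)
\]
for all vector fields $w,z$. Since $e_3^\sharp=J\kappa e_3$, we have $(\p_3w)^\sharp=Qw^\sharp$, where
\[
Q\psi\coloneqq\kappa\p_3\psi-(\psi\cdot\na\kappa)e_3 .
\]
The second equation in \eqref{mhd} becomes
\begin{equation}\label{ind}
\beta_t=Qv+J^{-1}\beta\cdot\na v-\hat v_jY_j\beta+q_1(\beta,v),\qquad\text{where }\hat v\coloneqq\frac{v}{J\rho}.
\end{equation}
Here and below, $q_1$ and $q_2$ are bilinear expressions with smooth coefficients which contain no derivatives.

We test the first equation in \eqref{mhd} with $\phi$, where $\psi=\phi^\sharp\in\cV$, and use $-(B\cdot\na B,\phi)=(b,\p_3\phi)+(b,b\cdot\na\phi)$. This gives
\begin{equation}\label{mom}
(Gv_t,\psi)+\fa(v,\psi)+(G\beta,Q\psi)+\fc(\beta,\psi)-\fc(v,\psi)=0,\qquad\psi\in\cV,
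\end{equation}
where $\fa(v,\psi)\coloneqq\nu(\na u,\na\phi)$ and
\[
\fc(\beta,\psi)\coloneqq(b,b\cdot\na\phi)=(M\beta\otimes\beta,\na\psi)+(q_2(\beta,\beta),\psi).
\]

Our test functions are $N^kw$ with $w\in\cV$. By \eqref{inter} and \eqref{Lb},
\begin{equation}\label{test}
\na N^kw=L^k\na w,\qquad\|N^kw\|_{r+1}\lec\|\na N^kw\|_r=\|\na w\|_{r+2k},\qquad r\in\R .
\end{equation}
The form $\fa$ has smooth coefficients, and its principal part is $(a\na v,\na\psi)$ with a pointwise positive definite tensor $a$. Let $k\ge2$ be even. By \eqref{calc}, \eqref{Lb}, and \eqref{test},
\[
\fa(w,N^kw)=(aL^{k/2}\na w,L^{k/2}\na w)+O(\|\na w\|_{k-1}\|\na w\|_k),
\]
and so, by interpolation,
\begin{equation}\label{garding}
\fa(w,N^kw)\ge c\|\na w\|_k^2-C\|\na w\|_{k-2}^2 .
\end{equation}
Similarly, for $w,w'\in\cV$,
\begin{equation}\label{inertia}
|(Gw',N^kw)|\lec\|w'\|_{k-1}\|N^kw\|_{1-k}\lec\|\na w'\|_{k-2}\|\na w\|_k .
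\end{equation}

\subsection{A Hardy inequality along the field lines}\label{S23}

Let $\varrho\coloneqq h-(x_3-g)^2$. Then $\p_3^2\varrho=-2$ and $\varrho\circ\Phi=\sigma^2\rho$.

\begin{lem}\label{L5}
If $\dv B=0$ and $\|B-e_3\|_{C^1}$ is sufficiently small, then
\begin{equation}\label{hardy}
\|\phi\|\lec\|\varrho^{-1/2}\phi\|\le\|B\cdot\na\phi\|,\qquad\phi\in H^1_0(\Omega).
\end{equation}
\end{lem}

\begin{proof}
The smallness gives $(B\cdot\na)^2\varrho\le-1$. Let $f\coloneqq(B\cdot\na\varrho)/\varrho$, so that $B\cdot\na f+f^2=(B\cdot\na)^2\varrho/\varrho\le-1/\varrho$. For $\phi\in C_c^\infty(\Omega)$ we then have
\[
0\le\|B\cdot\na\phi-f\phi\|^2=\|B\cdot\na\phi\|^2+\int_\Omega(B\cdot\na f+f^2)|\phi|^2\le\|B\cdot\na\phi\|^2-\|\varrho^{-1/2}\phi\|^2 .
\]
The general case follows by density.
\end{proof}

\subsection{A local existence lemma}\label{S24}

In this subsection $\Omega$ is any smooth bounded domain. We allow a force $F\in C^\infty(\overline\Omega\times[0,1])$ on the right-hand side of the first equation in \eqref{mhd}, and we include it in the computation of the $u^{(j)}$. Let
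\[
|f|_n\coloneqq\sum_{2j\le n}\|\p_t^jf\|_{H^{n-2j}},\qquad\delta_k\coloneqq\|u_0\|_{H^{2k}}+\|B_0-e_3\|_{H^{2k}}+\sup_{[0,1]}|F|_{2k}.
\]

\begin{lem}\label{L6}
If the data are smooth, divergence-free, and compatible, and $\delta_2$ is sufficiently small, then there is a unique solution $u,B\in C^\infty(\overline\Omega\times[0,1])$. For every $k\ge1$ such that $\delta_k\le1$, it satisfies $|u|_{2k}+|b|_{2k}\lec\delta_k$ on $[0,1]$.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the set of smooth divergence-free fields $\tilde u$ on $\overline\Omega\times[0,1]$ which vanish on $\p\Omega$ and satisfy $\p_t^j\tilde u(0)=u^{(j)}$ for all $j$. Put
\[
Z_k[\tilde u](t)\coloneqq\sup_{[0,t]}|\tilde u|_{2k}^2+\int_0^t|\tilde u|_{2k+1}^2 .
\]
The Borel series $u_0+\sum_{j\ge1}\chi(\lambda_jt)t^ju^{(j)}/j!$, with a cutoff $\chi$ and large enough $\lambda_j$, is an element of $\mathcal K$ with $Z_1(1)\lec\delta_2^2$. We start an iteration from it.

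Given $\tilde u\in\mathcal K$, let $\tilde B=e_3+\tilde b$ be the push-forward of $B_0$ by the flow of $\tilde u$. It is smooth and divergence-free, and it solves the second equation in \eqref{mhd} with velocity $\tilde u$. Let $u$ solve the nonstationary Stokes system with datum $u_0$ and force $\dv\Sigma+F$, where $\Sigma\coloneqq\tilde B\otimes\tilde B-e_3\otimes e_3-\tilde u\otimes\tilde u$. Its formal time derivatives at $t=0$ are the $u^{(j)}$. A Stokes solution with smooth data is smooth up to $t=0$ when all these derivatives vanish on the boundary \cite{T}, so $u\in\mathcal K$. The energy inequality for $\p_t^ku$, the stationary Stokes estimates for $\p_t^ju$ with $j<k$, and the trace inequality in time give
\[
Z_k[u](t)\lec|u(0)|_{2k}^2+\int_0^t\bigl(|\Sigma|_{2k}^2+|F|_{2k}^2\bigr).
\]
The usual commutator estimate for the transport equation gives
\[
\ddt\|\tilde b\|_{H^{2k}}\lec\|\tilde u\|_{H^{2k+1}}(1+\|\tilde b\|_{H^2})+\|\tilde u\|_{H^3}\|\tilde b\|_{H^{2k}} .
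\]
Since $H^i\cdot H^j\subset L^2$ for $i,j\ge0$ with $i+j\ge2$, we have $|ff'|_n\lec|f|_{n'}|f'|_n+|f|_n|f'|_{n'}$ for $2\le n'\le n\le2n'$. Also, $|\tilde b|_n\lec\|\tilde b\|_{H^n}+|\tilde u\otimes\tilde B|_{n-1}$ by the equation for $\tilde B$. Using the latter for $n=2k-1$ and then for $n=2k$, we get $|\tilde b|_{2k}+|\Sigma|_{2k}\le C_k(\|\tilde b\|_{H^{2k}}+|\tilde u|_{2k})$. The recursion defining the $u^{(j)}$ gives $|u(0)|_{2k}\le C_k\delta_k$. Hence
\begin{equation}\label{volt}
Z_k[u](t)\le C_k\Bigl(\delta_k^2+\int_0^tZ_k[\tilde u]\Bigr),
\end{equation}
where $C_k$ depends only on upper bounds for $\delta_k$ and $Z_{\max(k-1,1)}[\tilde u](1)$.

By \eqref{volt}, a bound $Z_k(t)\le K\mathrm e^{C_kt}$ with $K\ge C_k\delta_k^2$ passes from $\tilde u$ to $u$. For $k=1$ and small $\delta_2$ this keeps $Z_1(1)\le1$ along the iteration. By induction on $k$, the iterates are bounded in every $Z_k$. The differences $w_n$ of consecutive iterates satisfy $z_{n+1}(t)\lec\int_0^tz_n$, where $z_n(t)\coloneqq\sup_{[0,t]}\|w_n\|^2+\int_0^t\|\na w_n\|^2$, by the $L^2$ estimates for the two equations. So the iterates converge to a smooth solution, and the same estimate gives uniqueness. The last claim follows from \eqref{volt} with $\tilde u=u$, by Gronwall's lemma and induction on $k$.
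\end{proof}

\section{Proof of the main result}\label{S3}

We set
\[
s\coloneqq2m,\qquad\tau\coloneqq T_0+t,\qquad\ell\coloneqq[\na v]_{m+3},
\]
and consider a smooth solution on $[0,T]$, where $T\ge1$, which satisfies \eqref{small} and
\begin{equation}\label{boot}
[\beta]_{m+3}+\tau\ell\le\gamma\qquad\text{on }[0,T].
\end{equation}
The large constant $T_0\ge1$ and the small constant $\gamma>0$ are chosen at the end of Section~\ref{S33}. The constants in \eqref{low}, in \eqref{high}, and in Sections~\ref{S31}--\ref{S33} do not depend on them. By \eqref{Ld}, we have $\|u\|_{C^1}+\|b\|_{C^1}\lec\gamma$, so Lemma~\ref{L5} applies to $B(t)$.

In Section~\ref{S31} we construct an energy $E\sim\|u_t\|^2+\|\na u\|^2$ such that
\begin{equation}\label{low}
\ddt E+cD\le0,
\end{equation}
with $D$ as in \eqref{defD}. In Section~\ref{S32} we construct $\cE\sim\|\beta\|_s^2+\|\p_t^mv\|^2$ such that
\begin{equation}\label{high}
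\ddt\cE+c[\na v]_s^2\le C\bigl([\na v]_{s-2}^2+\|\beta\|_s\cR\bigr),
\end{equation}
where
\[
\cR\coloneqq\|\p_3v\|_{s-1}+\|\na v\|_{s-2}+\gamma\|\na v\|_{s-1}+\ell\|\beta\|_s .
\]
It is essential that the full gradient of order $s-1$ enters $\cR$ only with a small factor. In Section~\ref{S33} we deduce from these two inequalities that
\begin{equation}\label{weighted}
\sup_{[0,T]}\tau^{-1}\|\beta\|_s^2+\int_0^T\tau^{s-1-k}[\na v]_k^2\lec\varepsilon^2,\qquad k=0,1,\dots,s,
\end{equation}
uniformly in $T$.

We first show how \eqref{weighted} implies Theorem~\ref{T1}. For this, and for later use, we record that
\begin{equation}\label{bt}
[\beta_t]_{m+2}\lec\ell,\qquad\|\beta_t\|_{s-3}\lec\|\na v\|_{s-3}+\ell\|\beta\|_s,\qquad[\beta_t]_{s-2}\lec[\na v]_{s-2}+\ell\|\beta\|_s .
\end{equation}
Indeed, $[v]_k+[\hat v]_k\lec[\na v]_k$ by \eqref{Lb} and \eqref{Lc}, and likewise for the norms $\|\cdot\|_k$. The first two bounds thus follow from \eqref{ind}, \eqref{prod}, and \eqref{boot}. In the same way we get $[\beta_t]_{s-2}\lec[\na v]_{s-2}+\ell[\beta]_{s-1}$. Since $[\beta]_{s-1}\lec\|\beta\|_s+[\beta_t]_{s-2}$ and $\ell\le\gamma$, the third bound follows by absorption.

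On a time interval of length one we have $\sup[f]_k^2\lec\int[f]_{k+2}^2$. Hence \eqref{weighted} gives
\begin{equation}\label{point}
[\na v]_k\lec\varepsilon\tau^{-(s-3-k)/2},\qquad0\le k\le s-3 .
\end{equation}
As $m\ge10$, this shows that $\ell\lec\varepsilon\tau^{-2}$, and so $\ell\|\beta\|_s\lec\varepsilon^2\tau^{-3/2}$. By \eqref{bt}, the Cauchy--Schwarz inequality, and \eqref{weighted} with $k=s-3$,
\begin{equation}\label{bint}
\sup_{[0,T]}\|\beta\|_{s-3}\le\|\beta(0)\|_{s-3}+\int_0^T\|\beta_t\|_{s-3}\lec\varepsilon .
\end{equation}
Using the first bound in \eqref{bt} and \eqref{Ld}, we conclude that
\begin{equation}\label{improved}
[\beta]_{m+3}+\tau\ell+\|u\|_{C^4}+\|b\|_{C^{m-3}}\lec\varepsilon\qquad\text{on }[0,T].
\end{equation}

Let $\varepsilon_0$ be small in terms of $\gamma$ and $T_0$. By Lemma~\ref{L6} with $k=m$, the solution exists on $[0,1]$ and satisfies \eqref{boot} there. As long as \eqref{boot} holds, \eqref{improved} improves it to the bound $\gamma/2$. It also keeps $(u,b)$ small in $H^4$, so that Lemma~\ref{L6} extends the solution smoothly by one unit of time. By continuity, the solution is global, and \eqref{weighted}--\eqref{improved} hold for all $T$.

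By \eqref{bint} and \eqref{Ld}, $B(t)$ converges in $C^{m-3}$ to a field $B_\infty$. By \eqref{point} and \eqref{Ld},
\[
\|u\|_{C^{k+1}}\lec\|\na v\|_{2k+3}\lec\varepsilon\tau^{-(m-3-k)},\qquad0\le k\le m-5 .
\]
For such $k$ we also have $\|B_t\|_{C^k}\lec\|u\|_{C^{k+1}}\|B\|_{C^{k+1}}\lec\|u\|_{C^{k+1}}$, and integration in time gives \eqref{decay}. Finally, $\|u_t\|\to0$ by \eqref{point}, so letting $t\to\infty$ in \eqref{mhd} yields \eqref{mhs}. It remains to prove \eqref{low}, \eqref{high}, and \eqref{weighted}.

\subsection{The energy of the time derivative}\label{S31}

We differentiate the first equation in \eqref{mhd} in time and test it with $\phi\coloneqq u_t+\lambda u$, where $0<\lambda\le1$. Since $B_t=B\cdot\na u-u\cdot\na b$, we obtain
\[
(u_{tt},\phi)+\nu(\na u_t,\na\phi)+(B\cdot\na u,B\cdot\na\phi)=(u\cdot\na b,B\cdot\na\phi)+(B_t\cdot\na b-u_t\cdot\na u-u\cdot\na u_t,\phi).
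\]
By \eqref{hardy}, each of $\|u\|$, $\|u_t\|$, $\|B_t\|$, $\|\phi\|$, and $\|B\cdot\na\phi\|$ is at most $CD^{1/2}$. The right-hand side is therefore $O(\gamma D)$. Moreover,
\[
(B\cdot\na u,B\cdot\na u_t)=\frac12\ddt\|B\cdot\na u\|^2-(B\cdot\na u,B_t\cdot\na u),
\]
and the last term is $O(\|\na u\|_{L^\infty}D)=O(\gamma D)$. Thus
\[
E\coloneqq\frac12\|u_t\|^2+\frac12\|B\cdot\na u\|^2+\frac{\lambda\nu}2\|\na u\|^2+\lambda(u_t,u)
\]
satisfies
\[
\ddt E+\nu\|\na u_t\|^2-\lambda\|u_t\|^2+\lambda\|B\cdot\na u\|^2\le C\gamma D .
\]
We fix $\lambda$ small in terms of $\nu$ and the Poincar\'e constant of $\Omega$. Then $E\sim\|u_t\|^2+\|\na u\|^2$, and \eqref{low} holds for small $\gamma$.

The undifferentiated velocity is recovered from $D$ through
\begin{equation}\label{recover}
\|\na v\|_{-1}^2\lec D,\qquad\|\p_3v\|^2\lec D+\gamma^2\|\na v\|^2 .
\end{equation}
The first bound combines \eqref{La} and \eqref{hardy}. The second follows from $Qv=(\p_3u)^\sharp$, the identity $\p_3u=B\cdot\na u-b\cdot\na u$, and $\|v\|^2\lec D$.

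\subsection{The high-order estimate}\label{S32}

Here we prove \eqref{high}. Let
\[
\zeta\coloneqq L^m\beta,\qquad w\coloneqq N^mv,\qquad\psi\coloneqq N^sv=N^mw .
\]
Then $\|\zeta\|=\|\beta\|_s$, $\dv\zeta=0$, and $w,\psi\in\cV$. The main step is the identity
\begin{equation}\label{key}
(G\beta,Q\psi)+\fc(\beta,\psi)=\frac12\ddt(G\zeta,\zeta)+O(\|\beta\|_s\cR).
\end{equation}

We begin with the linear term. By \eqref{inter},
\[
(L^s-N^s)v=\sum_{i=0}^{s-1}L^{s-1-i}(2S+2)N^iv ,
\]
and so $\|(L^s-N^s)v\|_{-s}\lec\|\na v\|_{s-2}$, by \eqref{test}. Since $\p_3\psi=L^s\p_3v$, this and \eqref{calc} give
\[
\|Q\psi-L^sQv\|_{-s}\lec\|\p_3v\|_{s-1}+\|v\|_{s-1}+\|\na v\|_{s-2}\lec\cR ,
\]
where we used \eqref{Lb} in the last step. Likewise $\|L^mQv\|_{-1}=\|Qv\|_{s-1}\lec\cR$, while $\|L^m(G\beta)-G\zeta\|_1\lec\|\beta\|_s$. By the symmetry of $L$,
\begin{equation}\label{key1}
(G\beta,Q\psi)=(G\zeta,L^mQv)+O(\|\beta\|_s\cR).
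\end{equation}

Next, we have $\fc(\beta,\psi)=(L^m(M\beta\otimes\beta),\na w)+(q_2(\beta,\beta),\psi)$, and \eqref{test} shows that
\begin{equation}\label{testnorms}
\|\psi\|_{-s}+\|\na w\|_{-1}+\|w\|\lec\|\na v\|_{s-1}.
\end{equation}
By \eqref{prod}, $\|q_2(\beta,\beta)\|_s\lec\gamma\|\beta\|_s$. By the Leibniz rule on $\Sp^4$,
\[
L^m(M\beta\otimes\beta)=M\zeta\otimes\beta+M\beta\otimes\zeta+R ,
\]
where $R$ is a sum of products $\p^i\beta\,\p^j\beta$ with $i,j\le s-1$ and $i+j\le s$. After one more differentiation, \eqref{prod} gives $\|R\|_1\lec\gamma\|\beta\|_s$. Since $\dv\zeta=0$ and $w$ vanishes on $\p\BB$,
\[
|(M\beta\otimes\zeta,\na w)|=|(\zeta\cdot\na(M\beta),w)|\lec\gamma\|\beta\|_s\|w\| .
\]
In view of \eqref{testnorms}, we have shown that
\begin{equation}\label{key2}
\fc(\beta,\psi)=(M\zeta,\beta\cdot\na w)+O(\|\beta\|_s\cR).
\end{equation}

We now apply $L^m$ to \eqref{ind}. As $L^m\na v=\na w$, the bounds \eqref{prod} and \eqref{Lb} yield
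\[
\|L^m(J^{-1}\beta\cdot\na v)-J^{-1}\beta\cdot\na w\|+\|L^mq_1(\beta,v)\|\lec\gamma\|\na v\|_{s-1}+\ell\|\beta\|_s\le\cR .
\]
The commutator of $L^m$ with $Y_j$ has order $s$ on $\Sp^4$, and so
\[
L^m(\hat v_jY_j\beta)=\hat v_jY_j\zeta+(L^m\hat v_j)Y_j\beta+R' ,
\]
where $R'$ is a sum of products $\p^i\hat v\,\p^{i'}\beta$ with $i\le s-1$, $i'\le s$, and $i+i'\le s+1$. By \eqref{prod} and \eqref{Lc}, $\|R'\|\lec\gamma\|\hat v\|_{s-1}+\ell\|\beta\|_s\lec\cR$. In the middle term we use the factor $\rho$ contained in $Y_j$. Namely, by \eqref{calc}, \eqref{Lb}, and \eqref{Lc},
\[
\|(L^m\hat v_j)Y_j\beta\|\lec\|\na\beta\|_{L^\infty}\|\rho L^m\hat v\|\lec\gamma\bigl(\|v\|_s+\|\hat v\|_{s-1}\bigr)\lec\gamma\|\na v\|_{s-1}.
\]
Altogether,
\[
\bigl\|\zeta_t-L^mQv-J^{-1}\beta\cdot\na w+J^{-1}v\cdot\na\zeta\bigr\|\lec\cR .
\]
We take the inner product with $G\zeta$. Since $M$ is symmetric and $v\in\cV$, we have $(M\zeta,v\cdot\na\zeta)=-\frac12((v\cdot\na M)\zeta,\zeta)=O(\ell\|\beta\|_s^2)$. Comparing the result with \eqref{key1} and \eqref{key2} proves \eqref{key}.

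We insert $\psi$ in \eqref{mom} and use \eqref{garding}, \eqref{inertia}, and \eqref{key}. The term $|\fc(v,\psi)|\lec\ell\|\na v\|_s^2$ can be absorbed, and we arrive at
\begin{equation}\label{j0}
\ddt(G\zeta,\zeta)+c\|\na v\|_s^2\le C\bigl(\|\na v_t\|_{s-2}^2+\|\na v\|_{s-2}^2+\|\beta\|_s\cR\bigr).
\end{equation}

For the time derivatives no cancellation is needed. Let $1\le j\le m$ and $k=s-2j$. We differentiate \eqref{mom} $j$ times in $t$, for a fixed test function, and then choose this function to be $N^k\p_t^jv$. By \eqref{test}, the last three terms contribute at most $C\Xi\|\na\p_t^jv\|_k$, where
\[
\Xi\coloneqq[\beta_t]_{s-2}+[\beta\otimes\beta_t]_{s-2}+[v\otimes v]_s .
\]
By \eqref{prod}, $[\beta\otimes\beta_t]_{s-2}\lec\gamma[\beta_t]_{s-2}+[\beta_t]_{m+2}[\beta]_{s-2}$ and $[v\otimes v]_s\lec\ell[\na v]_s$. Hence \eqref{bt} gives
\begin{equation}\label{Xi}
\Xi\lec[\na v]_{s-2}+\ell\|\beta\|_s+\gamma[\na v]_s .
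\end{equation}
For $1\le j<m$, we deduce from \eqref{garding} and \eqref{inertia} that
\begin{equation}\label{jmid}
\|\na\p_t^jv\|_{s-2j}^2\le C\bigl(\|\na\p_t^{j+1}v\|_{s-2j-2}^2+[\na v]_{s-2}^2+\Xi^2\bigr).
\end{equation}
For $j=m$ the test function is $\p_t^mv$ itself, and therefore
\begin{equation}\label{jtop}
\ddt(G\p_t^mv,\p_t^mv)+c\|\na\p_t^mv\|^2\le C\Xi^2 .
\end{equation}
We add \eqref{j0}, \eqref{jmid}, and \eqref{jtop} with the weights $\Lambda^j$, $j=0,\dots,m$. If the constant $\Lambda$ is large, the first terms on the right-hand sides of \eqref{j0} and \eqref{jmid} are absorbed by the next inequality. The last term in \eqref{Xi} is absorbed for small $\gamma$, and $\ell^2\|\beta\|_s^2\le\|\beta\|_s\cR$. This proves \eqref{high} with
\[
\cE\coloneqq(G\zeta,\zeta)+\Lambda^m(G\p_t^mv,\p_t^mv).
\]

\subsection{Derivation of the weighted bound}\label{S33}

Here we prove \eqref{weighted}. By Lemma~\ref{L6}, $E(0)+\cE(0)\lec\varepsilon^2$. Set
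\[
I\coloneqq\int_0^T\bigl(\tau^sD+\tau^{-1}[\na v]_s^2\bigr).
\]
Interpolating between the norms of orders $-1$ and $s$, and using \eqref{recover}, we find that
\begin{equation}\label{int0}
\tau^{s-1}\|\na v\|^2\lec(\tau^sD)^{\frac s{s+1}}\bigl(\tau^{-1}\|\na v\|_s^2\bigr)^{\frac1{s+1}} .
\end{equation}
Since $E\lec D+\|\na v\|^2$, the inequality \eqref{low} implies that
\[
\ddt(\tau^sE)+c\tau^sD\le C\tau^{s-1}\bigl(D+\|\na v\|^2\bigr).
\]
For large $T_0$ the first term on the right is absorbed. We treat the second one by \eqref{int0} and Young's inequality, and obtain
\begin{equation}\label{Ibound}
I\lec T_0^s\varepsilon^2+\int_0^T\tau^{-1}[\na v]_s^2 .
\end{equation}

Next, on any time interval $K$ of length one,
\begin{equation}\label{intK}
\int_K[f]_k^2\lec\Bigl(\int_K\|f\|^2\Bigr)^{1-k/s}\Bigl(\int_K[f]_s^2\Bigr)^{k/s},\qquad0\le k\le s .
\end{equation}
To see this, let $f_n$ be the component of $f$ in $\cH_n$, and put $a_n\coloneqq\|f_n\|_{L^2(K\times\BB)}$ and $a_n'\coloneqq(n+1)^sa_n+\|\p_t^mf_n\|_{L^2(K\times\BB)}$. Interpolation in time gives $\|\p_t^jf_n\|_{L^2(K\times\BB)}\lec a_n^{1-2j/s}(a_n')^{2j/s}$. Thus, for $2j\le k$,
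\[
(n+1)^{k-2j}\|\p_t^jf_n\|_{L^2(K\times\BB)}\lec a_n^{1-k/s}(a_n')^{k/s},
\]
and \eqref{intK} follows from H\"older's inequality in $n$.

Since $T\geq1$, we may cover $[0,T]$ by unit subintervals with bounded overlap. On each of them $\tau$ changes at most by a factor of two. Therefore \eqref{int0} and \eqref{intK} give
\begin{equation}\label{allk}
\int_0^T\tau^{s-1-k}[\na v]_k^2\lec I,\qquad0\le k\le s .
\end{equation}
In particular,
\begin{equation}\label{err1}
\int_0^T\bigl([\na v]_{s-2}^2+\gamma^2\|\na v\|_{s-1}^2\bigr)\lec(T_0^{-1}+\gamma^2)I .
\end{equation}
By \eqref{recover} and \eqref{allk}, we also have $\int_0^T\tau^{s-1}\|\p_3v\|^2\lec(T_0^{-1}+\gamma^2)I$. Consequently,
\begin{equation}\label{err2}
\int_0^T\|\p_3v\|_{s-1}^2\le\int_0^T\bigl(\tau^{s-1}\|\p_3v\|^2\bigr)^{\frac1s}\bigl(\tau^{-1}\|\na v\|_s^2\bigr)^{1-\frac1s}\lec(T_0^{-1}+\gamma^2)^{\frac1s}I .
\end{equation}

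We now multiply \eqref{high} by $\tau^{-1}$ and write $\tau^{-1}\ddt\cE=\ddt(\tau^{-1}\cE)+\tau^{-2}\cE$. Since $\ell\le\gamma\tau^{-1}$, Young's inequality shows that, for small $\gamma$,
\[
C\tau^{-1}\|\beta\|_s\cR\le\tau^{-2}\cE+C'\bigl(\|\p_3v\|_{s-1}^2+\|\na v\|_{s-2}^2+\gamma^2\|\na v\|_{s-1}^2\bigr).
\]
Integrating in time and using \eqref{Ibound}, \eqref{err1}, and \eqref{err2}, we get
\[
\sup_{[0,T]}\tau^{-1}\cE+I\le CT_0^s\varepsilon^2+C(T_0^{-1}+\gamma^2)^{\frac1s}I ,
\]
where $C$ does not depend on $T$, $T_0$, or $\gamma$. We fix $T_0$ so large and $\gamma$ so small that the last term is at most $I/2$. As $I$ is finite, this and \eqref{allk} give \eqref{weighted}. The proof of Theorem~\ref{T1} is complete.

\subsection{The final state}\label{S34}

Here we prove Theorem~\ref{T2}. Let $\eta(t)$ be the flow of $u$, so that $B(t)\circ\eta(t)=B_0\cdot\na\eta(t)$. By \eqref{decay}, $\int_0^\infty\|u\|_{C^2}<\infty$. Thus $\eta(t)$ converges in $C^1$ to a volume-preserving diffeomorphism which fixes $\p\Omega$ pointwise, and $B_\infty$ is a rearrangement of $B_0$.

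For the minimality we adapt the argument by which smooth Euler flows are shown to minimize the action over short times \cite{Br}. By \eqref{mhs}, we may normalize $P_\infty$ and extend it to $\R^3$ so that $\|P_\infty\|_{C^2}\lec\varepsilon$. Any rearrangement $B'$ of $B_0$ is a rearrangement of $B_\infty$ by a map $x+\xi(x)$, where $\xi$ is Lipschitz and vanishes on $\p\Omega$. As this map preserves volume,
\[
0=\int_\Omega\bigl(P_\infty(x+\xi)-P_\infty(x)\bigr)=(\na P_\infty,\xi)+O(\varepsilon\|\xi\|^2).
\]
Hence, by \eqref{mhs} and \eqref{hardy},
\[
\|B'\|^2=\|B_\infty+B_\infty\cdot\na\xi\|^2=\|B_\infty\|^2-2(\na P_\infty,\xi)+\|B_\infty\cdot\na\xi\|^2\ge\|B_\infty\|^2+c\|\xi\|^2
\]
for small $\varepsilon$. So $B_\infty$ is the unique minimizer. The same computation shows that $e_3$ is the unique minimizer among its own rearrangements, which gives the second assertion.

For the last assertion, we hold $B_*$ in place by a force and then switch the force off. Let $\chi\in C^\infty([0,1])$ equal $1$ near $t=0$ and $0$ near $t=1$, and let $F\coloneqq-\chi(t)B_*\cdot\na B_*$. The pair $(0,B_*)$ is a stationary solution of the forced system near $t=0$, so it is compatible. Let $(u_0,B_0)$ be the value at $t=1$ of the solution given by Lemma~\ref{L6}. These data are compatible for the unforced system, since $F=0$ near $t=1$, and $B_0$ is a rearrangement of $B_*$. Finally, Lemma~\ref{L6} with $k=m+1$ and the Sobolev embedding give
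\[
\|u_0\|_{C^{2m}}+\|B_0-e_3\|_{C^{2m}}\lec\|B_*-e_3\|_{C^{2m+3}} .
\]

\subsection{The case of a spherical shell}\label{S35}

Here we prove Proposition~\ref{P3}. The obstruction is a field line which touches the wall between its two ends. Such lines are a known source of current sheets in solar physics \cite{LW}.

Suppose that Theorem~\ref{T1} holds in $\Omega=\{1<|x|<2\}$. For small $\delta>0$, let
\[
B_*\coloneqq e_3+\delta x_3(-x_2,x_1,0),
\]
and construct $(u_0,B_0)$ from $B_*$ as at the end of Section~\ref{S34}; that construction works in any smooth bounded domain. By uniqueness, the solution is axisymmetric. Hence so are $B_\infty$ and $P_\infty$. As above, $B_\infty$ is the rearrangement of $B_*$ by a $C^1$ diffeomorphism.

In cylindrical coordinates $(r,\theta,x_3)$, the curve $r=1$, $\theta=\delta x_3^2/2$, $|x_3|\le\sqrt3$, parametrized by $x_3$, is an integral curve of $B_*$. It meets $\p\Omega$ at $x_3=-\sqrt3$, $0$, and $\sqrt3$, where $\theta$ equals $3\delta/2$, $0$, and $3\delta/2$. The diffeomorphism fixes these three points, so an integral curve $X$ of $B_\infty$ passes through them in the same order. Since $B_\infty=e_3+O(\delta)$, the curve $X$ stays near the line $r=1$, $\theta=0$, where $\theta$ is single-valued. By \eqref{mhs}, $X''=\na P_\infty(X)$, and $\p_\theta P_\infty=0$. Therefore the angular momentum $r^2\theta'$ is constant along $X$, and $\theta$ is monotone. This contradicts the three values of $\theta$ found above.

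\end{document}
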